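# THE STIFFNESS THEOREM FOR RANDOM DYNAMICS ON $p$-ADIC SURFACES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove a *Stiffness Theorem* for finitely supported random walks on non-elementary groups of automorphisms of K3 and Enriques surfaces over a $p$-adic field: an ergodic stationary measure is invariant unless it is carried by an invariant algebraic curve. Neither good reduction nor the presence of parabolic elements is assumed. Over $\mathbf Q_p$, when the group contains an element of infinite order acting along a genus one fibration, we classify the stationary measures that give no mass to curves and deduce an equidistribution theorem. The proof combines an entropy inequality, valid on non-Archimedean manifolds of every dimension, with a study of random stable manifolds.

## 1. Introduction.

Let $X$ be a smooth projective surface over a finite extension $k$ of $\mathbf Q_p$, and let $\nu$ be a finitely supported probability measure on $\operatorname{Aut}(X)$. We study the Markov chain
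$$x_{n+1}=\omega_n(x_n),\qquad x_0\in X(k),\tag{R}$$
where the $\omega_n$ are independent with law $\nu$. A probability measure $\mu$ on the compact space $X(k)$ is *stationary* if
$$\mu=\sum_g\nu(g)\,g_*\mu.\tag{S}$$
Let $\Gamma$ be the group generated by the support of $\nu$. Following Furstenberg ([F]), the chain is called *stiff* if every stationary measure is $\Gamma$-invariant.

If $\Gamma$ acts on a projective model of $X$ over the integers of $k$, then it acts by isometries, and stiffness is elementary. Without such a model the action can have saddle periodic points (Section 3, Example (iii)), and the problem is of the same nature as over $\mathbf R$ or $\mathbf C$.

This article settles the stiffness problem for non-elementary groups acting on $p$-adic K3 and Enriques surfaces. Theorem 3.1 shows that *every ergodic stationary measure which is not carried by a $\Gamma$-invariant curve is $\Gamma$-invariant*. Theorem 3.2 treats groups over $\mathbf Q_p$ that contain a fibrewise translation of infinite order. For these, every ergodic stationary measure that gives no mass to curves is the normalized volume of an open set. In particular, almost every Wehler surface over $\mathbf Q_p$ splits into finitely many open and closed pieces, and the chain equidistributes in its piece from every starting point.

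There are three steps. Theorem 2.1 bounds the Furstenberg entropy by the rate of volume contraction along an *invariant* subbundle, in any dimension. On an area-preserving surface, a non-invariant stationary measure therefore has a non-random stable direction. Lemma 3.3 shows that the stable manifolds themselves are then non-random. Theorem 4.1 shows that this can only happen on an algebraic curve.

Stiffness was proved for tori by Bourgain, Furman, Lindenstrauss and Mozes ([B-F-L-M]), and for real and $p$-adic homogeneous spaces by Benoist and Quint ([B-Q]). Brown and Rodriguez Hertz ([B-R.1]) treated diffeomorphisms of real surfaces; see [B-E-F-R] and [B-Z] for real manifolds of higher dimension. Cantat and Dujardin ([C-D.1]) used [B-R.1] to prove stiffness theorems for real projective surfaces, and Roda ([Ro]) studied hyperbolic stationary measures on complex ones. The closest $p$-adic result is due to Cantat and Jang ([C-J]). It concerns the $\mathbf Z_p$-points of affine surfaces, where the action is isometric. We know of no earlier stiffness theorem for non-isometric actions on $p$-adic K3 surfaces.

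Theorem 2.1 is a sharpened, non-Archimedean form of the invariance principle of Ledrappier, Baxendale and Crauel ([L], [Ba], [Cr]; see also [B-R.2]). In that principle the bound involves all the negative Lyapunov exponents. Our proof averages entropy over scales, as in [H-S], and uses the filtration of Harder and Narasimhan ([H-N]). Submodularity was applied to random walks by Bénard and He ([B-H]). The comparison of stable curves with limit classes in the Néron–Severi space, carried out in the Appendix, is adapted from [C-D.1].

## 2. Setting and preliminary results.

In this section $k$ is any non-Archimedean local field. Denote its ring of integers by $\mathcal O$, a uniformizer by $\varpi$, and the order of the residue field by $q$. Normalize $|\varpi|=1/q$, and take logarithms to base $q$. Give $V:=k^d$ and its exterior powers the maximum norm. A *lattice* is a compact open $\mathcal O$-submodule of $V$. There are countably many lattices. Put $L_0:=\mathcal O^d$.

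Let $M$ be a compact $k$-analytic manifold of dimension $d$. It is a finite disjoint union of copies of $\mathcal O^d$. Fix such charts; they identify every tangent space with $V$. Let $\nu$ be a finitely supported probability measure on the analytic diffeomorphisms of $M$, and let $\mu$ be an ergodic stationary measure. Define
$$\Omega:=(\operatorname{supp}\nu)^{\mathbf N},\qquad P:=\nu^{\mathbf N},\qquad f^n_\omega:=\omega_{n-1}\circ\cdots\circ\omega_0 .$$
If $\theta$ is the shift on $\Omega$, the map $T(\omega,x):=(\theta\omega,\omega_0x)$ preserves $m:=P\times\mu$ and is ergodic ([Ki], Chapter I).

By (S), $g_*\mu\le\mu/\nu(g)$ for $g\in\operatorname{supp}\nu$. The *Furstenberg entropy*
$$h:=\sum_g\nu(g)\int\log\frac{dg_*\mu}{d\mu}(gx)\,d\mu(x)$$
is therefore finite. It is non-negative, and it vanishes exactly when $\mu$ is invariant.

An *invariant subbundle* is a measurable family of subspaces $E(x)\subseteq V$ such that $Dg(x)E(x)=E(gx)$ for $\mu$-a.e. $x$ and all $g\in\operatorname{supp}\nu$. Its dimension is constant. If $\xi(x)$ is a unit vector in the top exterior power of $E(x)$, set
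$$\chi(E):=\sum_g\nu(g)\int\log\|Dg(x)\xi(x)\|\,d\mu(x),\qquad\chi(0):=0 .$$

We use two standard facts.

(A) If $\varphi$ is measurable and a.e. finite, and $\varphi\circ T-\varphi$ is integrable, then this difference has integral zero and $\varphi\circ T^n=o(n)$ a.e. This follows from Birkhoff's theorem and recurrence.

(B) (The multiplicative ergodic theorem over local fields, [Ra].) There are numbers $\lambda_1>\dots>\lambda_r$ and, for a.e. $(\omega,x)$, subspaces $V=W_1\supset\dots\supset W_{r+1}=0$ such that
$$\frac1n\log\|Df^n_\omega(x)v\|\to\lambda_i\quad(v\in W_i\setminus W_{i+1}),\qquad\frac1n\log|\det Df_\omega^n(x)|\to\sum_i\lambda_i\dim(W_i/W_{i+1}).$$

The first proposition attaches to $\mu$ a function on the lattices of each tangent space.

**Proposition 2.1.**

*There are measurable functions $F_x(L)$, $\delta(x)$ and $c(g,x)$ such that the following hold for $\mu$-a.e. $x$, all lattices $L,L'$ and all $g\in\operatorname{supp}\nu$:*

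(i) *$F_x(L_0)=0$, and $0\le F_x(L)-F_x(L')\le\log[L':L]$ if $L\subseteq L'$.*

(ii) *$F_x(\varpi L)=F_x(L)+\delta(x)$.*

(iii) *$F_x(L\cap L')+F_x(L+L')\le F_x(L)+F_x(L')$.*

(iv) *$F_{gx}(Dg(x)L)=F_x(L)+c(g,x)$.*

*Moreover, $c$ is $\nu\times\mu$-integrable, with integral $h$.*

*Proof.*

For large $n$, the sets $x+\varpi^nL$ form a finite partition of $M$. Put
$$I_n(x):=-\log\mu(x+\varpi^nL_0),\qquad F_{n,L}(x):=-\log\mu(x+\varpi^nL)-I_n(x),$$
with $F_{n,L}:=0$ for the finitely many remaining $n$. If $L\subseteq L'$, then
$$\mu\{x:\mu(x+\varpi^nL)<\epsilon\,\mu(x+\varpi^nL')\}\le\epsilon\,[L':L].$$
Comparing both $L$ and $L_0$ with $L\cap L_0$, we see that $(F_{n,L})_n$ is bounded in $L^2(\mu)$. Choose a sequence $N\to\infty$ along which $N^{-1}\sum_{n\le N}F_{n,L}$ converges weakly for every $L$. Call the limit $x\mapsto F_x(L)$.

Let $B$ be a ball with $\mu(B)>0$, and let $n$ be large. For $L\subseteq L'$, the mean of $F_{n,L}-F_{n,L'}$ over $B$ is a conditional entropy, and lies between $0$ and $\log[L':L]$. For arbitrary $L,L'$, the mean over $B$ of
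$$F_{n,L}+F_{n,L'}-F_{n,L\cap L'}-F_{n,L+L'}$$
is the mutual information of the partitions defined by $L$ and $L'$, conditional on the one defined by $L+L'$. It is therefore non-negative. Since $B$ is arbitrary, (i) and (iii) follow. Assertion (ii) follows by averaging the identity
$$F_{n,\varpi L}-F_{n,L}=(I_{n+1}-I_n)+(F_{n+1,L}-F_{n,L}).$$

For (iv), Taylor's formula for $g$ and $g^{-1}$ gives $g(x+\varpi^nL)=gx+\varpi^nDg(x)L$ for all $x$, once $n$ is large. The lattice $L':=Dg(x)L$ is a locally constant function of $x$, and
$$F_{n,L'}(gx)-F_{n,L}(x)=\log\frac{g_*\mu(gx+\varpi^nL')}{\mu(gx+\varpi^nL')}+\big(I_n(x)-I_n(gx)\big).\tag{1}$$
For a fixed lattice $L'$, the ratio in (1) is at most $1/\nu(g)$, and it is less than $\epsilon$ on a set of $\mu$-measure at most $\epsilon$. By martingale convergence, its logarithm therefore tends in $L^2(\mu)$ to $\log(dg_*\mu/d\mu)(gx)$. The last term in (1) is independent of $L$, and has $\nu\times\mu$-integral zero by (S). Composition with $g$ is bounded on $L^2(\mu)$, so we may average (1) and pass to the weak limit. This gives (iv) and the last assertion. □

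**Proposition 2.2.**

*There are invariant subbundles $E_1\subset\dots\subset E_l=TM$ and constants $c_j\ge0$ with $\sum c_j\le1$, such that the following is true for $\mu$-a.e. $x$. For every subspace $W\subseteq V$, the limit*
$$\rho_x(W):=-\lim_{n\to\infty}\frac1nF_x\big(L_0+\varpi^{-n}(L_0\cap W)\big)$$
*exists and satisfies*
$$\rho_x(W)\le\sum_jc_j\dim(W\cap E_j(x)).\tag{2}$$
*For $W=V$, both sides equal $\delta(x)$.*

*Proof.*

Given a basis $v_1,\dots,v_d$ of $L_0$ and $b\in\mathbf Z^d$, write
$$L_b:=\bigoplus_i\varpi^{-b_i}\mathcal Ov_i,\qquad R(b):=-F_x(L_b).$$
Apply Proposition 2.1 (iii) to $L_b$ and $\varpi^{-t}L_0$, where $t\in\mathbf Z$, and then use (ii). This gives
$$R(b)\le R(\min(b,t))+R((b-t)^+),\tag{3}$$
the operations being taken coordinatewise.

Choose the basis so that part of it spans $W$. Then (3) shows that $-F_x(L_0+\varpi^{-n}(L_0\cap W))$ is subadditive in $n$. Thus $\rho_x(W)$ exists. It is an infimum of locally constant functions of $W$, and so is upper semicontinuous on each Grassmannian. By (i), $\rho_x$ is increasing and $0\le\rho_x(W)\le\dim W$. By (ii), $\rho_x(V)=\delta(x)$.

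Property (i) also shows that the limit does not change if $L_0$ is replaced by another lattice. Hence (iv) gives $\rho_{gx}(Dg(x)W)=\rho_x(W)$. Given $W$ and $W'$, use the lattice spanned by a basis adapted to both. Then (iii) gives
$$\rho_x(W)+\rho_x(W')\le\rho_x(W\cap W')+\rho_x(W+W').\tag{4}$$

Start with $E_0:=0$. If $E_{j-1}\ne V$, put
$$s_j:=\max_{W\supsetneq E_{j-1}}\frac{\rho_x(W)-\rho_x(E_{j-1})}{\dim W-\dim E_{j-1}}.$$
The maximum is attained, by semicontinuity. By (4), a sum of maximizers is a maximizer. Let $E_j$ be the largest one. The construction stops at $E_l=V$, and $1\ge s_1\ge\dots\ge s_l\ge0$.

These objects are measurable in $x$, by the measurable projection theorem. They are equivariant, because they are determined by $\rho_x$. By ergodicity, $l$ and the $s_j$ are constant.

Finally, apply (4) to $W\cap E_j$ and $E_{j-1}$. By the definition of $s_j$,
$$\rho_x(W\cap E_j)-\rho_x(W\cap E_{j-1})\le s_j\big(\dim(W\cap E_j)-\dim(W\cap E_{j-1})\big),$$
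with equality when $W=V$. Summing over $j$ gives (2) with $c_j:=s_j-s_{j+1}$ and $s_{l+1}:=0$. □

**Theorem 2.1.**

*There is an invariant subbundle $E$, possibly zero, such that $h\le-\chi(E)$. In particular, $\mu$ is invariant if $\chi(E)\ge0$ for every invariant subbundle $E$.*

*Proof.*

Fix a typical $(\omega,x)$, and put $A_n:=Df^n_\omega(x)$. Proposition 2.1 (iv) and Birkhoff's theorem give
$$-F_x(A_n^{-1}L_0)=\sum_{j<n}c(\omega_j,f^j_\omega x)=nh+o(n).\tag{5}$$
Choose a basis $v_1,\dots,v_d$ of $L_0$ adapted to the filtration in (B), and let $\lambda(v_i)$ be the exponent of $v_i$. Fix $\epsilon>0$ and set $b_i:=\lfloor-n(\lambda(v_i)+\epsilon)\rfloor$. For large $n$, (B) shows that $L_b\subseteq A_n^{-1}L_0$, and that the logarithm of the index is $d\epsilon n+o(n)$. By (5) and Proposition 2.1 (i),
$$nh\le R(b)+d\epsilon n+o(n).$$

Now apply (3) successively at the distinct values of the $b_i$. Divide by $n$, let $n\to\infty$, and then let $\epsilon\to0$. The result is
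$$h\le-\lambda_1\rho_x(V)+\sum_{i=2}^r(\lambda_{i-1}-\lambda_i)\rho_x(W_i).$$
Insert (2), recalling that it is an equality for $V$, and sum by parts:
$$h\le-\sum_jc_j\sum_i\lambda_i\dim\frac{W_i\cap E_j(x)}{W_{i+1}\cap E_j(x)}.$$
The inner sum is the sum of the exponents of a basis of $E_j(x)$ adapted to the filtration. The norm of a wedge product is at most the product of the norms, so this sum is at least $\chi(E_j)$, by Birkhoff's theorem. Thus $h\le-\sum_jc_j\chi(E_j)$. Since $c_j\ge0$ and $\sum c_j\le1$, the theorem follows. □

## 3. The stiffness theorem.

*From now on, $k$ is a finite extension of $\mathbf Q_p$, and $K$ is the completion of its algebraic closure.*

Let $X\subseteq\mathbf P^N$ be a smooth, geometrically connected projective surface over $k$. Put $M:=X(k)$, and assume that it is not empty. Give $X(K)$ the usual projective ultrametric.

By the implicit function theorem, $M$ is covered by finitely many disjoint balls of $X(K)$, each isomorphic over $k$ to the closed unit polydisc. We use these as charts. Thus $x+v$ makes sense for $x\in M$ and $v\in K^2$ with $\|v\|\le1$. By compactness there is $C>1$ such that, for $g\in\operatorname{supp}\nu$, the Taylor coefficients of degree $j$ of $g^{\pm1}$ at points of $M$ have modulus at most $C^j$, and the Taylor series represent these maps for $\|v\|<1/C$.

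Write $\mathbf D_r:=\{t\in K:|t|\le r\}$.

**Definition 3.1.**

By the Hodge index theorem, $\Gamma$ acts isometrically on the hyperbolic space attached to the real Néron–Severi space of $X_K$. Call $\Gamma$ *non-elementary* if it contains two loxodromic isometries with no common fixed point at infinity.

**Hypothesis (NE).**

$H^1(X,\mathcal O_X)=0$, the measure $\nu$ is finitely supported on $\operatorname{Aut}(X)$, and $\Gamma$ is non-elementary.

**Hypothesis (V).**

There is a non-zero rational section $\Xi$ of a positive power of the canonical bundle such that $g^*\Xi=c_g\Xi$, with a constant $c_g$ of modulus one, for every $g\in\Gamma$.

**Examples.**

(i) K3 and Enriques surfaces have $H^1(X,\mathcal O_X)=0$ and satisfy (V). Indeed, the square of the canonical bundle has a nowhere vanishing section $\Xi$, unique up to a scalar. It defines a finite measure $\operatorname{vol}:=|\Xi|^{1/2}$ on $M$. Comparing total masses gives $|c_g|=1$.

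(ii) A *Wehler surface* is a smooth surface of degree $(2,2,2)$ in $(\mathbf P^1)^3$. It is a K3 surface. It has three involutions $\iota_x,\iota_y,\iota_z$, which exchange the roots of its equation in one variable. For a general Wehler surface they generate a non-elementary group ([C-D.1]).

(iii) Take a Wehler surface with equation
$$x^2+y^2+cxy+x^2y^2+z\,S(x,y,z)=0,\qquad S(0,0,0)\neq0 .$$
The origin is fixed by $\iota_x\iota_y$. The derivative there has determinant $1$ and trace $c^2-2$. If $|c|>1$, the origin is a saddle, and the action on $M$ is not equicontinuous.

**Definition 3.2.**

An *entire curve* is a rigid analytic map $\psi:\mathbf A^1_K\to X_K$. It is *contracted by* $\omega\in\Omega$ if the diameter of $f^n_\omega(\psi(\mathbf D_r))$ tends to zero for every $r$.

**The Stable Curves.**

The next three lemmas concern the following situation.

**Hypothesis (L).**

$\mu$ is an ergodic stationary measure with $\chi(TM)\ge0$, and $E$ is an invariant line field with $\chi(E)<0$.

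Choose a measurable basis $e_1(x),e_2(x)$ of $\mathcal O^2$ with $e_1(x)\in E(x)$. For $z=(\omega,x)$, the matrix of $D\omega_0(x)$ in these bases is upper triangular. Call its diagonal entries $\alpha(z),\beta(z)$. Their moduli lie in $[1/C,C]$, and
$$\int\log|\alpha|\,dm=\chi(E)<0,\qquad\int\log|\beta|\,dm\ge-\chi(E).$$
Fix a rational number $\kappa\in(0,-\chi(E))$. Put $\epsilon:=\kappa/8$ and $\gamma:=q^{-\kappa/2}$. Define
$$u(z):=\sup_{n\ge0}q^{\kappa n}\prod_{j<n}|\alpha(T^jz)|,\qquad w(z):=\sup_{n\ge0}q^{\kappa n}\prod_{j<n}|\beta(T^jz)|^{-1},\qquad Q:=\max(u,w).$$
These functions are finite a.e., and
$$u=\max(1,q^\kappa|\alpha|\,u\circ T),\qquad w=\max(1,q^\kappa|\beta|^{-1}w\circ T).\tag{6}$$
Hence $Q\circ T\le CQ$, and $\log Q\circ T-\log Q$ is bounded. By (A), $\log Q(T^nz)=o(n)$ a.e. Let $Z_0$ be a set of full measure on which all these statements hold along the whole forward orbit.

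For $z=(\omega,x)\in Z_0$, put $x_n:=f^n_\omega x$, and let $u_n,w_n,Q_n$ be the values at $T^nz$. Set
$$\ell_n=\ell_n(z):=\sup_{j\ge0}q^{-\epsilon|j-n|}Q_j .$$
Then $\ell_n\ge Q_n$, $q^{-\epsilon}\le\ell_{n+1}/\ell_n\le q^\epsilon$, and $\log\ell_n=o(n)$. All the suprema above are attained, so they lie in $q^{\mathbf Q}=|K^\times|$. For a small constant $\eta\in q^{\mathbf Q}$, choose $a_n,b_n\in K$ with
$$|a_n|=\eta^2\ell_n^{-2}u_n^{-1},\qquad|b_n|=\eta^3\ell_n^{-4}w_n .$$
Note that $|b_n|\le\eta|a_n|$. Define the boxes
$$B_n(z):=\{x_n+a_nt\,e_1(x_n)+b_ns\,e_2(x_n):t,s\in\mathbf D_1\}.\tag{7}$$

The following lemma is an ultrametric version of the stable manifold theorem of Pesin and Ruelle ([Ru]).

**Lemma 3.1.**

*Assume (L), and let $\eta$ be sufficiently small. For every $z=(\omega,x)\in Z_0$ there are analytic functions $\sigma_n:\mathbf D_1\to\mathbf D_1$, with $\sigma_n(0)=\sigma_n'(0)=0$, whose graphs $\mathcal W_n(z):=\{s=\sigma_n(t)\}\subseteq B_n(z)$ have the following properties:*

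(i) *$\omega_n(\mathcal W_n(z))\subseteq\mathcal W_{n+1}(z)$, and $f_\omega^n(\mathcal W_0(z))$ lies within distance $\gamma^n$ of $x_n$.*

(ii) *If $f^j_\omega y\in B_j(z)$ for all $j\ge n$, then $f^n_\omega y\in\mathcal W_n(z)$.*

(iii) *There is an injective entire curve $\psi_z$, contracted by $\omega$, which maps $0$ to $x$ and maps $\mathbf D_1$ isomorphically onto $\mathcal W_0(z)$.*

(iv) *If $z'=(\omega,y)\in Z_0$, then $\mathcal W_0(z)$ and $\mathcal W_0(z')$ have the same germ at every common $K$-point.*

*Proof.*

In the coordinates (7), the map $\omega_n$ takes the form
$$(t,s)\mapsto\big(\hat\alpha_nt+R_n(t,s),\ \hat\beta_ns+S_n(t,s)\big).$$
Here $R_n$ and $S_n$ consist of terms of degree at least two, except for a multiple of $s$ in $R_n$. By (6), there is $c_0>0$, independent of $z,n,\eta$, such that
$$c_0\le|\hat\alpha_n|\le\gamma,\qquad|\hat\beta_n|\ge1/\gamma .$$
We also have $|b_n/a_{n+1}|\le\eta q^{3\epsilon}$ and $|a_n^2/b_{n+1}|\le\eta q^{4\epsilon}$. So for small $\eta$, the series $R_n,S_n$ converge on the unit polydisc and all their coefficients have modulus less than $c_0$.

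Consider the sequences $(\sigma_n)$ of analytic maps $\mathbf D_1\to\mathbf D_1$ with $\sigma_n(0)=\sigma_n'(0)=0$. They form a complete space in the supremum metric. The transformation
$$\sigma_n(t)\longmapsto\hat\beta_n^{-1}\Big[\sigma_{n+1}\big(\hat\alpha_nt+R_n(t,\sigma_n(t))\big)-S_n(t,\sigma_n(t))\Big]$$
preserves this space and contracts distances by the factor $\gamma$. Its fixed point gives graphs with $\omega_n(\mathcal W_n)\subseteq\mathcal W_{n+1}$. In the coordinate $t$, the induced map is
$$U_n(t)=\hat\alpha_nt\,(1+t\,r_n(t)),\qquad\sup_{\mathbf D_1}|r_n|<1 .$$
This proves (i).

If $(t,s)$ and its image $(t',s')$ both lie in the unit polydisc, then
$$|s'-\sigma_{n+1}(t')|=|\hat\beta_n|\,|s-\sigma_n(t)|.$$
Iterating this identity proves (ii).

For (iii), the form of $U_n$ shows that the limit
$$H_n:=\lim_{j\to\infty}(\hat\alpha_n\cdots\hat\alpha_{n+j})^{-1}U_{n+j}\circ\dots\circ U_n$$
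exists uniformly on $\mathbf D_1$, and that $\sup|H_n(t)/t-1|<1$. Thus $H_n$ is an automorphism of $\mathbf D_1$, and $H_{n+1}\circ U_n=\hat\alpha_nH_n$. Let $\Phi_n:\mathbf D_1\to\mathcal W_n$ be the parametrization by $t$. The maps
$$\zeta\mapsto(f^n_\omega)^{-1}\circ\Phi_n\circ H_n^{-1}(\hat\alpha_0\cdots\hat\alpha_{n-1}\zeta)$$
are injective, are defined on discs of radii at least $\gamma^{-n}$, and extend one another. They define $\psi_z$, which is contracted by $\omega$ by construction.

For (iv), suppose that the two curves have a common point. By (i), $f^n_\omega(\mathcal W_0(z'))$ lies within distance $\gamma^n$ of $x_n$. Since $\gamma^n/|b_n|\to0$, it lies in $B_n(z)$ for all large $n$. By (ii), both curves are then contained in the smooth curve $(f_\omega^n)^{-1}(\mathcal W_n(z))$, for large $n$. So their germs at a common point coincide. □

The next lemma uses a partition of the kind introduced by Mañé ([M]); cf. [L-Y].

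**Lemma 3.2.**

*Assume (L) and $h>0$. Let $G\subseteq M$ be measurable. For a.e. $(\omega,x)\in\Omega\times G$, the point $x$ is a limit of points $y\ne x$ such that*
$$y\in G\cap\mathcal W_0(\omega,x),\qquad(\omega,y)\in Z_0 .$$

*Proof.*

It is enough to treat the points of a set $\Lambda:=\{Q\le Q^*\}$ of positive measure. Let $\tau$ be the first return time on $\Lambda$, extended by zero outside $\Lambda$. It is integrable, by Kac's lemma. For a large integer $N_0$, put $N:=N_0(1+\tau)$.

Partition $\Omega\times M$ according to the letter $\omega_0$, the value of $N$, and the ball of radius $q^{-N}$ containing $x$. This countable partition $\mathcal P$ has finite entropy, because $N$ is integrable. Put $\mathcal A:=\bigvee_{n\ge0}T^{-n}\mathcal P$. The coordinate $\omega$ is constant on each atom of $\mathcal A$.

We first show that, for $N_0$ large and a.e. $z=(\omega,x)\in\Lambda$,
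$$\mathcal A(z)\subseteq\{\omega\}\times\mathcal W_0(z).\tag{8}$$
Let $(\omega,y)\in\mathcal A(z)$ and $d_n:=\|f^n_\omega y-x_n\|$. All the $d_n$ are at most $q^{-N_0}$, so $d_n\le C^{|n-j|}d_j$ for all $n,j\ge0$.

Choose $c\ge4$ with $C^{1/c}\le q^\epsilon$. Each $j\ge0$ belongs to an interval between consecutive visits to $\Lambda$. If this interval has length $\tau$, then
$$d_j\le C^\tau q^{-N_0(1+\tau)},\qquad Q_j\le Q^*C^\tau .$$
For $N_0$ large, it follows that $d_j\le\eta^3Q_j^{-c}$ for every $j$. Consequently
$$d_n\le\eta^3\min\big(1,C^{|n-j|}Q_j^{-c}\big)\le\eta^3\big(q^{\epsilon|n-j|}/Q_j\big)^4 .$$
The infimum over $j$ gives $d_n\le\eta^3\ell_n^{-4}\le|b_n|$. Now (8) follows from Lemma 3.1 (ii).

Next we show that the conditional measures $m^{\mathcal A}_z$ have no atoms. Define
$$\varphi(z):=m_z^{\mathcal A}(\{z\}),\qquad p_1(z):=m_z^{T^{-1}\mathcal A}(\mathcal P(z)),\qquad p_2(z):=\nu(\omega_0)\frac{d(\omega_0)_*\mu}{d\mu}(\omega_0x).$$
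Thus $p_2(z)$ is the conditional probability of $z$ given $Tz$. Both $p_1$ and $p_2$ are positive a.e. Computing $m_z^{T^{-1}\mathcal A}(\{z\})$ in two ways gives
$$p_1(z)\,\varphi(z)=\varphi(Tz)\,p_2(z).\tag{9}$$
Let $H(\nu)$ be the Shannon entropy of $\nu$. Then $-\int\log p_2\,dm=H(\nu)-h$. On the other hand, $-\int\log p_1\,dm$ is the entropy of $T$ with respect to $\mathcal P$. It is finite, and it is at least $H(\nu)$ because $\mathcal P$ determines $\omega_0$.

Suppose that $\varphi>0$ on a set of positive measure. By (9) and ergodicity, $\varphi>0$ a.e. Applying (A) to $\log\varphi$ shows that the two integrals are equal. This contradicts $h>0$. So the conditional measures have no atoms.

Finally, put $G':=Z_0\cap(\Omega\times G)$. Almost every $z\in G'$ belongs to the support of the restriction of $m^{\mathcal A}_z$ to $G'$. As this measure has no atoms, $z$ is a limit of other points of $G'\cap\mathcal A(z)$. Together with (8), this proves the lemma. □

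**Lemma 3.3.**

*Assume (L) and $h>0$. For $P\times P\times\mu$-a.e. $(\omega,\omega',x)$, the curves $\mathcal W_0(\omega,x)$ and $\mathcal W_0(\omega',x)$ have the same germ at $x$.*

*Proof.*

If an analytic function $\Delta$ has no zero in $\mathbf D_r$, where $r\in|K^\times|$, then its constant term strictly dominates all its other terms there. Hence
$$|\Delta'(t)|\le r^{-1}|\Delta(t)|,\qquad t\in\mathbf D_r.\tag{10}$$

Fix a typical $\omega$ and a number $\ell\in q^{\mathbf N}$. Let $G$ be the set of $y$ such that $(\omega,y)\in Z_0$, $\ell_0(\omega,y)\le\ell$, and the basis $e_1(y),e_2(y)$ has a prescribed reduction modulo $\varpi$. Countably many such sets cover almost all of $M$. Put $r:=\eta^2\ell^{-3}$. For each $y\in G$, the curve $\mathcal W_0(\omega,y)$ contains a graph
$$\{y+t\,e_1(y)+\phi_y(t)\,e_2(y):t\in\mathbf D_r\},\qquad|\phi_y(t)|\le\eta|t|.\tag{11}$$

Take $(\omega',x)\in\Omega\times G$ for which Lemma 3.2 holds, and let $y\to x$ be the points it provides. Use the unscaled coordinates $x+t\,e_1(x)+s\,e_2(x)$, and write $y=(t_y,s_y)$.

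The bases at $x$ and $y$ are congruent modulo $\varpi$. So when $\|y-x\|\le r$, the first coordinate maps the curve (11) isomorphically onto $\mathbf D_r$. That curve is therefore a graph $s=\tilde\phi_y(t)$ over $\mathbf D_r$. By Lemma 3.1 (iv) and the identity theorem, $\tilde\phi_y-\phi_x$ either vanishes identically or has no zero in $\mathbf D_r$. In both cases (10) gives
$$|\tilde\phi_y'(t_y)-\phi_x'(t_y)|\le r^{-1}|s_y-\phi_x(t_y)|.\tag{12}$$

Now write $\mathcal W_0(\omega',x)$ as a graph $s=\phi(t)$. It contains $y$, so $s_y=\phi(t_y)$ and $t_y\ne0$. By Lemma 3.1 (iv), its germ at $y$ is that of $\mathcal W_0(\omega',y)$, whose tangent at $y$ is $E(y)$. The curve (11) has the same tangent at $y$. Thus $\phi'(t_y)=\tilde\phi'_y(t_y)$.

For $\Delta:=\phi-\phi_x$, inequality (12) now reads
$$|\Delta'(t_y)|\le r^{-1}|\Delta(t_y)|,\qquad0\ne t_y\to0 .$$
If $\Delta$ had a zero of finite order $j\ge1$ at the origin, then $\Delta'(t)/\Delta(t)\sim j/t$ as $t\to0$, because $K$ has characteristic zero. This is impossible. Since $\Delta(0)=0$, we conclude that $\Delta\equiv0$. □

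We can now state the main result.

**Theorem 3.1.** *(Stiffness)*

*Assume Hypothesis (NE). Let $\mu$ be an ergodic stationary measure on $X(k)$ which is not carried by a $\Gamma$-invariant algebraic curve.*

(a) *If the sum $\chi(TM)$ of the two Lyapunov exponents of $\mu$ is non-negative, then $\mu$ is $\Gamma$-invariant.*

(b) *If Hypothesis (V) holds, then $\mu$ is $\Gamma$-invariant.*

Example (i) and ergodic decomposition give the following corollary.

**Corollary 3.1.1.** *(K3 and Enriques surfaces)*

*Let $X$ be a K3 or Enriques surface over a finite extension $k$ of $\mathbf Q_p$. Let $\nu$ be a finitely supported probability measure on $\operatorname{Aut}(X)$ whose support generates a non-elementary group with no invariant curve. Then every $\nu$-stationary probability measure on $X(k)$ is invariant.*

**Remarks.**

(i) Invariant curves have to be set aside. If $\Gamma$ acts on an invariant projective line through a non-elementary subgroup of $\mathrm{PGL}_2(k)$, that line carries a stationary measure but no invariant one.

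(ii) We do not assume that $\nu$ is symmetric or that $\mu$ is hyperbolic.

(iii) Theorem 2.1 holds in every characteristic. Lemmas 3.3 and 4.1 use characteristic zero, and we make no claim about surfaces over $\mathbf F_q((t))$.

*Proof of Theorem 3.1.*

Suppose that $\mu$ has atoms. By (S), the finitely many atoms of maximal mass form a $\Gamma$-invariant set. By ergodicity, $\mu$ is the uniform measure on this set, and so is invariant.

Suppose now that $\mu$ has no atoms. If it charged a curve, there would be finitely many irreducible curves of maximal mass, since distinct irreducible curves meet in null sets. By (S) their union would be invariant, and by ergodicity it would carry $\mu$. So $\mu$ gives no mass to curves. This includes curves defined over $K$, because the Zariski closure of a set of $k$-points is defined over $k$.

To prove (a), assume that $h>0$. Theorem 2.1 gives an invariant subbundle $E$ with $\chi(E)<0$. Since $\chi(TM)\ge0$, it is a line field, and (L) holds.

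By Fubini's theorem, we may fix a pair $(\omega,\omega')$ to which Theorem 4.1 of the Appendix applies, and for which Lemma 3.3 holds at $\mu$-a.e. $x$. Let $Y$ be the proper Zariski closed set given by Theorem 4.1. For $\mu$-a.e. $x$, the injective entire curves $\psi_{(\omega,x)}$ and $\psi_{(\omega',x)}$ are contracted by $\omega$ and $\omega'$ respectively, and they parametrize the same germ at $x$. Hence $x\in Y$. This gives $\mu(Y)=1$, a contradiction. Therefore $h=0$, and $\mu$ is invariant.

To prove (b), write $\Xi=\xi\cdot(dx_1\wedge dx_2)^{\otimes j}$ in the charts. The function $\log|\xi|$ is finite off a curve, and hence $\mu$-a.e. By (V),
$$j\log|\det Dg(x)|=\log|\xi(x)|-\log|\xi(gx)| .$$
The left side is bounded, so (A) gives $\chi(TM)=0$. Now apply (a). □

**Classification and Equidistribution.**

We end this section by identifying the invariant measures, under two further assumptions: $k=\mathbf Q_p$, and $\Gamma$ contains a fibrewise translation. We do not classify them without these assumptions. Local $p$-adic flows are used in a similar way in [C-J].

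**Theorem 3.2.**

*Let $X$ be a K3 or Enriques surface over $\mathbf Q_p$, and assume (NE). Suppose that some $g\in\Gamma$ of infinite order preserves every fibre of a genus one fibration defined over $\mathbf Q_p$.*

(a) *Every ergodic stationary measure is uniform on a finite orbit, or is carried by an invariant curve, or is the normalized restriction of $\operatorname{vol}$ to an invariant open set.*

(b) *Suppose also that $\Gamma$ preserves no non-empty proper Zariski closed set. Then $X(\mathbf Q_p)$ is a finite disjoint union of invariant open and closed sets $O_i$, and the ergodic stationary measures are exactly $\mu_i:=\operatorname{vol}|_{O_i}/\operatorname{vol}(O_i)$. For every $x\in O_i$ and $P$-a.e. $\omega$,*
$$\frac1n\sum_{j<n}\delta_{f^j_\omega x}\longrightarrow\mu_i\quad\text{weakly}.$$

*Proof.*

Let $\mu$ be ergodic and of neither of the first two kinds in (a). By Theorem 3.1 and its proof, $\mu$ is invariant and gives no mass to curves.

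The map $g^{12}$ acts by a translation on each smooth fibre. This translation has finite order on only countably many fibres, since no positive power of $g$ is the identity. So $\mu$-a.e. $x$ lies on a smooth fibre on which it has infinite order.

Fix such an $x$ and a local analytic section through it. The fibrewise exponential map gives coordinates $(b,v)$ on a box centred at $x$, in which $b$ is a coordinate on the base and the group law is addition in $v$. The $\mathbf Q_p$-points of the fibre through $x$ form a compact group, and the box meets this group in an open subgroup. Hence, after the range of $b$ is reduced, some power of $g^{12}$ acts on the box by
$$(b,v)\mapsto(b,v+\tau(b)),\qquad|\tau(b)|=|\tau(0)|\ne0 .$$
The conditional measures of $\mu$ on the fibres are then invariant under translation by $\tau(b)\mathbf Z_p=\tau(0)\mathbf Z_p$. So $\mu$ is invariant near $x$ under the local flow $\phi_s(b,v):=(b,v+s)$, for small $s$.

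Since $\Gamma$ is non-elementary, some conjugate of $g$ acts along a different fibration. The two fibrations are transverse off a curve. At $\mu$-a.e. $x$ we thus have two $\mu$-preserving local flows $\phi,\phi'$ with independent velocities.

In a fixed chart, these flows are isometries for small times. By the inverse function theorem, the points $\phi_s\phi'_{s'}(x)$ cover a ball about $x$. So sub-balls of this ball with equal radii have equal mass. The density of $\operatorname{vol}$ is locally constant, and therefore $\mu$ is a multiple of $\operatorname{vol}$ near $x$.

Let $O_\mu$ be the set of points near which $\mu$ is a positive multiple of $\operatorname{vol}$. It is open and invariant, and it has full $\mu$-measure. The multiple is constant, by ergodicity. This proves (a).

Under the assumption of (b), every ergodic stationary measure is of this third kind. Distinct ones are mutually singular, so their sets $O_\mu$ are disjoint. The closure of any orbit $\Gamma x$ is compact, and hence carries an ergodic stationary measure $\mu$. The orbit then meets the open set $O_\mu$, so $x\in O_\mu$.

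By compactness there are finitely many sets $O_\mu$, and they are closed. Each carries exactly one stationary measure. Breiman's theorem ([Br]) states that a Feller chain on a compact metric space with a unique stationary measure equidistributes almost surely from every starting point. This proves (b). □

Cantat and Dujardin proved that, on a very general complex Wehler surface, the group $\langle\iota_x,\iota_y,\iota_z\rangle$ preserves no non-empty proper Zariski closed set ([C-D.2], Theorem A). This property is unchanged by field automorphisms and field extensions, so it holds whenever the coefficients are algebraically independent over $\mathbf Q$. The element $\iota_x\iota_y$ has infinite order and preserves the fibres of $z$. Thus Theorem 3.2 (b) applies to this group on Haar-almost every Wehler surface over $\mathbf Q_p$ that has a $\mathbf Q_p$-point.

## 4. Appendix. Contracted Entire Curves.

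This appendix shows that two independent random sequences cannot contract entire curves with a common germ, except at the points of a proper subvariety. We assume (NE) and work over $K$. Write $\|\cdot\|_r$ for the Gauss norm on $\mathbf D_r$, which is multiplicative.

Recall that an entire function of one variable with finitely many zeros is a polynomial. We also need two facts on passing from polydiscs to affine space (see [Ch] for the second).

(C) Every line bundle on the analytic affine line is trivial.

(D) Finitely many entire functions of two variables, not all zero, have an entire common divisor $\Phi$ such that the quotients by $\Phi$ have finitely many common zeros in each polydisc.

Both hold on closed polydiscs, because Tate algebras are factorial. Normalize the solutions on increasing polydiscs at one fixed point. Two solutions differ by a unit. A unit on the polydisc of radius $R$ that equals $1$ at the fixed point is $1+O(r/R)$ on a polydisc of radius $r$ containing that point. So the normalized solutions converge, which gives (C) and (D).

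**Lemma 4.1.**

*Let $\psi,\tilde\psi$ be injective entire curves. Suppose that $\psi=\tilde\psi\circ\Theta$ near $0$, where $\Theta$ is an invertible analytic germ fixing $0$. Then $\Theta$ is a Möbius transformation, and the identity holds wherever $\Theta$ is finite. If $\Theta$ is not linear, both curves extend to morphisms from $\mathbf P^1$.*

*Proof.*

By (C), the curves have entire homogeneous coordinates $\psi_i$ and $\tilde\psi_i$ without common zeros. Apply (D) to the functions
$$\psi_i(\zeta)\tilde\psi_j(\xi)-\psi_j(\zeta)\tilde\psi_i(\xi).$$
The resulting function $\Phi$ vanishes on the germ of the graph of $\Theta$. Also, $\Phi(\zeta,\xi)=0$ implies $\psi(\zeta)=\tilde\psi(\xi)$. By injectivity, $\Phi(\zeta,\cdot)$ vanishes at one point at most. Hence it is a polynomial, for every $\zeta$.

Write $\Phi=\sum_j\Phi_j(\zeta)\xi^j$. A non-zero $\Phi_j$ has countably many zeros, and $K$ is uncountable. Choosing $\zeta$ outside all these zero sets shows that only finitely many $\Phi_j$ are non-zero. The same argument applies in the other variable, so $\Phi$ is a polynomial.

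Some irreducible factor of $\Phi$ vanishes on the graph of $\Theta$. Both projections of the corresponding algebraic curve are injective, and hence birational, since the characteristic is zero. So this curve is the graph of a Möbius transformation.

If $\Theta$ is not linear, then $\Theta(\infty)$ is finite, and $\tilde\psi\circ\Theta$ extends $\psi$ analytically to $\infty$. Meromorphic functions on $\mathbf P^1$ are rational, so the extension is a morphism. The same holds for $\tilde\psi$. □

Since $H^1(X,\mathcal O_X)=0$, the real Néron–Severi space is $\mathcal N:=\operatorname{Pic}(X_K)\otimes\mathbf R$. Fix a norm on it, and let $H$ be the hyperplane class. The next lemma collects the properties of the Nevanlinna characteristic that we need.

**Lemma 4.2.**

*There are real numbers $\operatorname{ht}_D(\psi,r)$, defined for entire curves $\psi$ and $r>0$ and linear in $D\in\mathcal N$, with the following properties:*

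(i) *$|\operatorname{ht}_D(g\circ\psi,r)-\operatorname{ht}_{g^*D}(\psi,r)|\le C_1\|D\|$ for $g\in\operatorname{supp}\nu$, where $C_1$ is independent of $D,\psi,r$.*

(ii) *$\operatorname{ht}_H(\psi,r)=0$ if $\psi(\mathbf D_r)$ has diameter less than $1$.*

(iii) *If $D$ is big, there is a proper Zariski closed set $Y$ such that $\operatorname{ht}_D(\psi,r)\to\infty$ as $r\to\infty$, for every non-constant $\psi$ with $\psi(0)\notin Y$.*

(iv) *In the situation of Lemma 4.1, $\operatorname{ht}_D(\psi,r)$ is bounded above as $r\to\infty$ if and only if $\operatorname{ht}_D(\tilde\psi,r)$ is.*

*Proof.*

Let $\mathcal L$ be a line bundle generated by finitely many sections $s_i$. Trivialize $\psi^*\mathcal L$, and put
$$\operatorname{ht}_{\mathcal L}(\psi,r):=\log\max_i\|\psi^*s_i\|_r-\log\max_i|\psi^*s_i(0)|.\tag{13}$$
Entire units are constant, so this does not depend on the trivialization.

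For another generating family $s'_j$, the ratio $\max|s_i|/\max|s_j'|$ is bounded above and away from zero on $X(K)$, by the Nullstellensatz. So (13) changes by an amount bounded independently of $\psi$ and $r$. Taking products of sections shows that (13) is additive in $\mathcal L$, up to an error bounded in the same way.

Choose a basis of $\mathcal N$ consisting of very ample classes and containing $H$. For $H$, use the coordinate sections. Define $\operatorname{ht}_D$ by (13) on this basis, and extend linearly. By additivity, the result agrees with (13) up to a uniformly bounded error for each globally generated bundle. Pulling back generating sections gives (i) on the basis, and hence for all $D$.

In (ii), all points of $\psi(\mathbf D_r)$ have the same reduction in $\mathbf P^N$. So one homogeneous coordinate has maximal modulus throughout $\mathbf D_r$. It has no zero there, and hence has constant modulus. This gives (ii).

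For (iii), Kodaira's lemma writes $D$ as the sum of an ample real class and a non-negative combination of curves $Y_j$. Put $Y:=\bigcup Y_j$. The ample class is a positive combination of very ample ones. For each of these, (13) tends to infinity, because a non-constant entire function is unbounded.

It remains to bound $\operatorname{ht}_{Y_j}$ from below. Let $s$ be the section defining $Y_j$, and write $\mathcal O(Y_j)=\mathcal L\otimes\mathcal L'^{-1}$ with $\mathcal L,\mathcal L'$ very ample. Let $s_i,s'_i$ be bases of their spaces of sections. Each $ss_i'$ is a section of $\mathcal L$, so
$$\|\psi^*s\|_r\,\max_i\|\psi^*s_i'\|_r\le\text{const}\cdot\max_i\|\psi^*s_i\|_r .$$
Since $\|\psi^*s\|_r\ge|\psi^*s(0)|>0$, the function $\operatorname{ht}_{Y_j}(\psi,\cdot)$ is bounded below.

For (iv), if $\Theta(\zeta)=c\zeta$, then $\operatorname{ht}_D(\psi,r)=\operatorname{ht}_D(\tilde\psi,|c|r)$. Otherwise both curves have polynomial homogeneous coordinates, and $\deg\psi^*D=\deg\tilde\psi^*D$. Both heights then equal $(\deg\psi^*D)\log r+O(1)$. □

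We use two results on the random walk $(f_\omega^n)^*=\omega_0^*\cdots\omega_{n-1}^*$ in the isometry group of $\mathcal N$.

(E) Since $\Gamma$ is non-elementary, there is $\lambda>0$ such that, for a.e. $\omega$,
$$\frac1n\log\|(f^n_\omega)^*\|\to\lambda,\qquad\frac{(f^n_\omega)^*H}{\|(f^n_\omega)^*H\|}\to e(\omega).$$
The class $e(\omega)$ is nef and isotropic, and its law has no atoms. These are Furstenberg's results for isometries of hyperbolic space; see [C-D.1], Section 5.

(F) ([K-M], Proposition 4.2.) Let $a(n,\omega)$ be an integrable subadditive cocycle over an ergodic map $\theta$, with $a(n,\omega)/n\to\lambda>0$. For a.e. $\omega$ there are an integer $j_0$ and infinitely many $n$ such that
$$a(n,\omega)-a(n-j,\theta^j\omega)\ge\lambda j/2,\qquad j_0\le j\le n .$$

**Theorem 4.1.**

*Assume (NE). For $P\times P$-a.e. $(\omega,\omega')$ there is a proper Zariski closed set $Y\subset X_K$ with the following property. Let $\psi,\tilde\psi$ be injective entire curves contracted by $\omega$ and $\omega'$ respectively. If they are immersions at $0$ and parametrize the same germ of curve there, then $\psi(0)\in Y$.*

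*Proof.*

Let $\psi$ be contracted by a typical $\omega$. Applying Lemma 4.2 (i) $n$ times gives
$$\operatorname{ht}_{(f^n_\omega)^*H}(\psi,r)\le\operatorname{ht}_H(f^n_\omega\circ\psi,r)+C_1\sum_{j=1}^n\|(f^{n-j}_{\theta^j\omega})^*H\|.\tag{14}$$
For fixed $r$, the first term on the right vanishes when $n$ is large, by Lemma 4.2 (ii).

The intersection form is Lorentzian and $H^2>0$. Hence $\|f^*H\|$ is comparable to the operator norm $\|f^*\|$, uniformly in $f\in\Gamma$. Apply (F) to $a(n,\omega):=\log\|(f^n_\omega)^*\|$. For infinitely many $n$, the sum in (14) is at most a constant, depending only on $\omega$, times $\|(f^n_\omega)^*H\|$. Here the terms with $j<j_0$ are controlled by the finiteness of $\operatorname{supp}\nu$.

Divide (14) by $\|(f^n_\omega)^*H\|$ and pass to the limit along these $n$. By (E) and linearity,
$$\sup_r\operatorname{ht}_{e(\omega)}(\psi,r)<\infty .$$
The same bound holds for $e(\omega')$ and $\tilde\psi$. Put $D:=e(\omega)+e(\omega')$. By Lemmas 4.1 and 4.2 (iv), $\operatorname{ht}_D(\psi,r)$ is bounded above as $r\to\infty$.

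By (E), the nef isotropic classes $e(\omega)$ and $e(\omega')$ are almost surely not proportional. The Hodge index theorem gives $D^2>0$, so the nef class $D$ is big. Let $Y$ be the set attached to $D$ by Lemma 4.2 (iii). It depends only on $(\omega,\omega')$, and it contains $\psi(0)$. □
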